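\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,enumerate,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\q}{\mathbf q}
\newcommand{\tr}{\mathbf t}
\newcommand{\sL}{\mathsf L}
\newcommand{\sR}{\mathsf R}
\newcommand{\sS}{\mathsf S}
\newcommand{\dd}{\mathsf d}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\mm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\len}{len}

\title{The supercritical tree-decorated map converges to Liouville quantum gravity}
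\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Choose uniformly a quadrangulation with $f$ faces together with a subtree with $k$ edges. Fredes and Sep\'ulveda showed that when $k$ is of order $\sqrt f$ the tree collapses to a point in the scaling limit. We identify the scaling limit above this threshold. There is a constant $C$ such that, for $\sqrt f\log^Cf\le k\le f+1$, the map with its graph distance, its degree measure and the contour of its tree converges to the $\sqrt2$-Liouville quantum gravity sphere decorated by a space-filling SLE$_8$. The convergence holds for the Gromov--Hausdorff--Prokhorov-uniform topology. Thus a tree that covers a fraction $f^{-1/2+o(1)}$ of the vertices already produces the same geometry as a spanning tree.
\end{abstract}
\maketitle

\section{Introduction}

Fix $1\le k\le f+1$ and choose uniformly a pair $(\q,\tr)$, where $\q$ is a rooted planar quadrangulation with $f$ faces and $\tr$ is a subtree with $k$ edges that contains the root edge. Fredes and Sep\'ulveda \cite{FS20} proposed this \emph{tree-decorated quadrangulation} as a bridge between two universality classes. For $k=1$ the map is uniform, and its scaling limit is the Brownian sphere. For $k=f+1$ the tree is spanning, and the expected limit is the sphere of $\sqrt2$-Liouville quantum gravity (LQG). The question behind the model is where, and how, the first geometry turns into the second.

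The natural place to look is $k\asymp\sqrt f$. Cutting along $\tr$ gives a quadrangulation with a simple boundary of length $2k$, and in this regime the latter converges to a Brownian disk \cite{BCFS}. It is shown in \cite{FS23} that gluing the disk along the tree creates no new geometry: the tree shrinks to a point, and the limit is the disk with its boundary identified. To our knowledge, no scaling limit was known for $k\gg\sqrt f$.

More is known about a neighbouring model, general planar maps with a spanning tree. Their encoding by a random walk is the discrete form of the mating of trees \cite{DMS}, and it yields their distance exponents \cite{GHS,DG20}. Their conformal embeddings converge to $\sqrt2$-LQG \cite{HY}, and a recent preprint \cite{OAI} proves that they converge to the $\sqrt2$-LQG sphere as metric measure spaces.

\subsection{Main results}
Let $d_\q$ be the graph distance, let $\mu_\q$ be the probability measure on vertices proportional to the degree, and let $\gamma_\tr:[0,1]\to\q$ follow the contour of $\tr$ at constant speed. Let $(\mathbb S,D_h,\mu_h)$ be the unit-area $\sqrt2$-LQG sphere with its metric \cite{DDDF,GM21} and its area measure. Let $\eta$ be an independent space-filling SLE$_8$ loop, parametrised by area and started at a uniform time.

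\begin{thm}\label{t.main}
There are a constant $C$ and deterministic numbers $a_{f,k}>0$ such that, as $f\to\infty$ with
\[
\sqrt f\,\log^Cf\le k\le f+1,
\]
the space $(\q,a_{f,k}^{-1}d_\q,\mu_\q,\gamma_\tr)$ converges in law to $(\mathbb S,D_h,\mu_h,\eta)$ for the Gromov--Hausdorff--Prokhorov-uniform topology of \cite{GM17}.
\end{thm}

The whole range $k=f^\beta$ with $1/2<\beta\le1$ therefore has a single scaling limit, and the model reaches it within a polylogarithmic factor of the critical size. Some such gap is needed: by \cite{FS23} and a diagonal argument, the tree still collapses along some sequences with $k/\sqrt f\to\infty$. Our constant $C$ is not explicit, and we do not describe the remaining window.

The proof starts from a bijection that encodes $(\q,\tr)$ by $2k$ letters, which are independent up to a global conditioning. The Brownian geometry survives up to the scale of $\ell\asymp f/k$ letters, and above this scale the letters approximate the mating of two independent Brownian trees. The model changes with $f$, and at scale $\ell$ we control distances only up to powers of $\log f$, through the peeling estimate of \cite{FS23}. We thus need a mechanism that turns a rough comparison into convergence.

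This mechanism is a rigidity statement, Theorem \ref{t.rigid}: any subsequential limit of the distances that satisfies an \emph{upper} moment bound is a constant multiple of the LQG metric. It has two ingredients. A Peierls estimate on the mated-CRT map shows that no path can exploit rare local events. A modification argument shows that if the limit has any shortcut, then the best Lipschitz constant strictly improves at large scales. By compactness, the logarithmic errors then disappear after $O(\log\log f)$ dyadic scales.

Several ideas come from earlier work. The bijection uses Schaeffer's blossoming trees \cite{Sch} and is closely related to that of Bernardi and Fusy \cite{BF}. Comparing optimal Lipschitz constants by forcing a geodesic through a shortcut is the strategy of Gwynne and Miller \cite{GM21}. Our counting argument follows the spirit of \cite{BK,AV,DG23}, and we bypass bad regions as in \cite{AP}. The preprint \cite{OAI} also describes local distances through finitely many time intervals with smoothed relative heights, uses moments of internal diameters at record scales, and identifies limits by changing the field. We use none of its results.

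Section \ref{s.prel} contains the encoding and the continuum objects. Section \ref{s.ic} proves the rigidity statement in infinite volume. Section \ref{s.id} applies it to the infinite discrete model, and Section \ref{s.fin} passes to finite volume. The bijection is proved in the appendix.

\section{Preliminaries}\label{s.prel}

\subsection{The tree-decorated map and its bijection}
By \cite{FS20}, $(\q,\tr)$ is obtained by gluing the boundary of $\q^b$ along the contour of $\tr$. Here $\tr$ is a uniform plane tree, and $\q^b$ is an independent uniform quadrangulation with $f$ inner faces and a simple boundary of length $2k$. Such quadrangulations have $f-k+1$ inner vertices, and their number is \cite{BG}
\begin{equation}\label{e.count}
3^{f-k}\frac{(3k)!}{k!\,(2k-1)!}\,\frac{(2f+k-1)!}{(f-k+1)!\,(f+2k)!}.
\end{equation}

We encode $\q^b$ by polygons with signed sides. A \textsc{blossom} is defined recursively. The trivial blossom is a single side of sign $+$, which is also its base. A non-trivial blossom is a quadrangle with one side as its base; one of the three other sides has sign $-$, and the remaining two are the bases of two blossoms. The signs of a blossom add up to $1$. A \textsc{petal} is a quadrangle with a distinguished corner whose sides, read from this corner, are a side of sign $-$ and the bases of three blossoms. Its signs add up to $2$.

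A \textsc{necklace} consists of a polygon $b_0,\dots,b_{2k-1}$, called the \textsc{hole}, whose sides all have sign $-$. On the outside of each $b_i$ are attached $G_i\ge0$ petals, by their distinguished corners, with $\sum_iG_i=k$. We go around the outside of the necklace and \textsc{label} its corners by the partial sums of the signs. We then glue the $+$ sides to the $-$ sides, cyclically, as opening to closing parentheses. Two corners are identified when they have the same label and one of the two arcs between them has no smaller label. The corners of minimal label give a marked vertex.

\begin{prop}\label{p.bij}
For $k\le f$, this is a bijection from necklaces with $f$ quadrangles to quadrangulations with $f$ inner faces, a simple boundary of length $2k$ and a marked inner vertex.
\end{prop}

\subsection{The infinite necklace}
Fix $\ell\in[1,\infty]$ and set $q=(1-1/\ell)/2$. In the \textsc{infinite necklace} the hole is a line $(b_i)_{i\in\Z}$, and the following choices are independent.
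\begin{itemize}
\item We have $\P(G_i=j)=2\cdot3^{-j-1}$ for $j\geq0$.
\item Each blossom is trivial with probability $1-q$. Otherwise it is built from two independent copies, with the $-$ side in a uniform position.
\item A two-sided simple random walk $\sL$ gives the contour of the tree.
\end{itemize}
The $i$-th \textsc{letter} consists of the petals at $b_i$ and the step $\sL_{i+1}-\sL_i$. Let $\sR_i$ be the label of the first corner at $b_i$. Then $\sR$ is a centred walk with steps $2G_i-1$, of variance $3$, whose law does not depend on $\ell$. By Kemperman's formula, $m$ blossoms contain $j$ quadrangles in total with probability
\begin{equation}\label{e.pm}
p_m(j)=\frac m{2j+m}\,\P(\mathrm{Bin}(2j+m,q)=j).
\end{equation}

The vertex $b_i$ and the vertices of its petals have \textsc{time} $i$. We do not perform the gluing, but record it by \textsc{links} of length zero. We link two corners with equal labels and no smaller label between them, and we link $b_i$ to $b_j$ if $\sL_i=\sL_j=\min_{[i,j]}\sL$. A \textsc{path} is a sequence of edges and links. Its length is its number of edges, and its \textsc{trace} is the set of times it visits. Graph distances are minimal lengths of paths.

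For an interval $I$, let $Y(I)-1$ be the maximum, over subintervals $J\subset I$, of the diameter of the vertices with times in $J$, using only paths with trace in $J$. The variable $Y(I)$ depends only on the letters in $I$, and it is monotone and subadditive. We write $Y(N)$ when $I$ has $N$ letters.

\begin{lemma}\label{l.labels}
If $N/\ell\to\infty$, then for each $T$ the labels at time $i$ differ from $\sR_i$ by $o(\sqrt N)$ in probability, uniformly in $|i|\le TN$. Moreover, $\|Y(N)\|_8\le C\sqrt N$ for $N\ge\ell$.
\end{lemma}
\begin{proof}
Let $W$ be the largest absolute label in a blossom started from $0$. For $\ell=\infty$, the explicit solution in \cite{BDG} gives $\P(W\ge x)\le Cx^{-2}$, and by pruning this holds for every $\ell$. The starting labels of the sub-blossoms form a branching random walk with mean offspring $1-1/\ell$ and centred steps in $\{-1,0,1\}$. The expected number of particles that are the first in their line to reach $\pm\lfloor x/2\rfloor$ is $\E[(1-1/\ell)^\tau]\le Ce^{-cx/\sqrt\ell}$, where $\tau$ is the corresponding exit time. Hence
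\[
\P(W\ge x)\le Cx^{-2}e^{-cx/\sqrt\ell}.
\]
This gives the first claim, and also $\E W^8\le C\ell^3$. Two corners with labels $x,y$ and minimal label $m$ between them are joined by a path of length $x+y-2m$ that stays between them. So $Y(N)-1$ is at most twice the oscillation of the labels, and the second claim follows.
\end{proof}

\subsection{Liouville quantum gravity}
Let $h$ be a $\sqrt2$-quantum cone, and let $\eta:\R\to\mathbb C$ be an independent space-filling SLE$_8$ parametrised by area. Let $Z=(L,R)$ be its boundary length process, let $D=D_h$, and let $d\in(2,4)$ be the dimension of $D$ \cite{DG20,GP}. We write $D(s,t)$ for $D(\eta(s),\eta(t))$ and $D_O$ for the internal metric of an open set $O$. Balls $B(z,r)$, diameters and lengths refer to $D$. For $X\in\{L,R\}$, put $d_X(s,t)=X_s+X_t-2\min_{[s,t]}X$, and write $s\sim_Xt$ if it vanishes. A \textsc{cell} is the image under $\eta$ of a compact interval. We use the following facts.

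\begin{enumerate}[(Q1)]
\item In suitable units $Z$ is a standard planar Brownian motion, and it determines the decorated surface. The curve $\eta$ is continuous and proper, and $\eta(s)=\eta(t)$ if and only if $s\sim_Lt$ or $s\sim_Rt$ \cite{DMS}. (No time has a non-trivial class for both relations, since planar Brownian motion does not hit points.) A cell with independent end times is a closed Jordan domain bounded by SLE$_2$-type arcs. As a curve-decorated quantum surface, it is a function of the increments of $Z$ on its interval \cite[Lemma 2.17]{AG}.
\item The metric $D$ is proper and geodesic, induces the Euclidean topology, and is locally determined by $h$. Adding a continuous function $\phi$ to $h$ multiplies the length element by $e^{\sqrt2\phi/d}$ \cite{GM21}. The metric obeys the LQG coordinate change rule, for all conformal maps simultaneously \cite{Dev}. In particular $D$ is a function of $Z$, and $(M^{-1/2}Z(M\cdot),M^{-1/d}D(M\cdot,M\cdot))$ has the law of $(Z,D)$.
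\item The curve $\eta$ is locally H\"older continuous for $D$ \cite[Theorem 1.4]{GS}.
\item An SLE$_2$ arc has Euclidean dimension $5/4$ \cite{Bef}. If it is independent of $h$, its $D$-dimension is $d/2>1$ by the KPZ formula \cite{GP}. Hence no geodesic segment is contained in finitely many cell boundaries.
\item For the unit-area sphere with its SLE$_8$ loop, $L$ and $R$ are independent Brownian excursions. The sphere is obtained from the cone by conditioning, and the cell $\eta([\delta,1-\delta])$ is the same function of the increments as in (Q1) \cite{MS}, \cite[Section 7.1]{AHS}.
\end{enumerate}

\begin{lemma}\label{l.weld}
Let $\varphi$ be a homeomorphism between open subsets of two such surfaces $h$ and $h'$, and let $\phi$ be continuous. Suppose that, off a locally finite union of cell boundaries, $\varphi$ is conformal and carries $h+\phi$ to $h'$ by the coordinate change rule. Then $\varphi$ carries $D_{h+\phi}$-lengths to $D_{h'}$-lengths.
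\end{lemma}
\begin{proof}
The boundaries are conformally removable \cite{JS,RS}, so $\varphi$ is conformal everywhere. After the change of coordinates, the two fields differ by a distribution that is locally in $H^{-s}$ for all $s>0$ and is supported on a set of dimension $5/4$. Such a distribution vanishes, and we conclude by (Q2).
\end{proof}

\subsection{Topologies and convergences}
Let $N$ be a power of $2$ and let $a>0$. Put $Z^N_t=(\sL_{Nt}/\sqrt N,\sR_{Nt}/\sqrt{3N})$. To each path we associate the quadruple $(s,t,F,\lambda)$ formed by its two end times and its trace, all divided by $N$, and its length divided by $a$. These quadruples form a closed subset $\cP$ of a locally compact space, where traces carry the Hausdorff distance. We give closed subsets the Fell topology, which is compact. Let $\sS(\ell,N,a)$ be the law of $(Z^N,\cP)$.

A \textsc{limit system} is a limit of such laws along a sequence with $N/\ell\to\infty$, for arbitrary normalisations $a$. Limit systems form a compact set. In a limit system $Z$ is a Brownian motion, so $\eta$ and $D$ are defined. For $M\in2^\Z$, we write $\sS^M$ for the image of $\sS$ when times are divided by $M$, $Z$ by $M^{1/2}$ and lengths by $M^{1/d}$. By Lusin's theorem, convergence of limit systems holds jointly with $D$.

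Limit systems have three immediate properties. For the last two we use Skorokhod's representation and Lemma \ref{l.labels}.
\begin{enumerate}[(P1)]
\item They are stationary. The increments of $Z$ on an open interval, together with the quadruples whose trace lies in it, are independent for disjoint intervals.
\item Each quadruple is a limit of discrete paths, and the $\eta$-images of their successive times are at distance $o(1)$. So $\eta(F)$ is connected. By extracting subsequences, we may cut a quadruple into finitely many quadruples whose lengths add up.
\item If $\eta(s)=\eta(t)$, then $(s,t,\{s,t\},0)\in\cP$. Indeed, minima of $X$ on non-overlapping dyadic intervals are distinct. Any two dyadic intervals that contain $s$ and $t$ are therefore eventually joined by a link.
\end{enumerate}

Let $\cL(c)$ be the closed set of limit systems in which, almost surely, $\lambda\ge cD(s,t)$ for every quadruple. A limit system is \textsc{regular}, with constant $B$, if it is the limit of a sequence such that
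\begin{equation}\label{e.reg}
\limsup\ \|Y(2^{-j}N)\|_8/a\le B\,2^{-j/d}\qquad\text{for all }j\ge0.
\end{equation}
For fixed $B$ this class is closed, and it is stable under $\sS\mapsto\sS^\eps$ for $\eps\le1$. Since $d<8$, a union bound shows that for every $T$
\begin{equation}\label{e.equi}
\lim_{j\to\infty}\limsup\ \Big\|\max\big\{Y(I):I\subset[-TN,TN],\ |I|\le2^{-j}N\big\}\Big\|_8\Big/a=0 .
\end{equation}
For an open set $O\subset\mathbb C$, define
\[
\dd_O(\eta(s),\eta(t))=\inf\{\lambda:(s,t,F,\lambda)\in\cP,\ \eta(F)\subset O\}.
\]
In a regular system, \eqref{e.equi} and (P3) make $\dd_O$ a well-defined continuous pseudo-metric on each component of $O$. Let $\cU(C)$ be the set of regular systems in which $\dd_O\le CD_O$ for every $O$. By cutting paths into short pieces, a regular system is in $\cU(C)$ if and only if, for some constant $A$, almost surely for all rational $s,t$,
\begin{equation}\label{e.conf}
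\exists\,(s,t,F,\lambda)\in\cP:\qquad \lambda\le CD(s,t),\qquad \eta(F)\subset\overline B(\eta(s),A\,D(s,t)).
\end{equation}
One can then take $A=2$. So $\cU(C)$ is closed among systems that are regular with a given constant.

\subsection{Locality}
A neighbourhood of a point may consist of several time intervals that are far apart. We need to know that their positions do not matter.

A \textsc{chart} is a list of rational lengths $l_1,\dots,l_m$ with two partitions $\pi_L,\pi_R$ of $\{1,\dots,m\}$. A \textsc{placement} is a sequence of disjoint closed intervals $I_1<\dots<I_m$ with these lengths. Its \textsc{data} $\xi$ consist of the increments of $Z$ on each interval, together with the relative heights $X(\min I_b)-X(\min I_a)$, for $X\in\{L,R\}$ and $a<b$ consecutive in a block of $\pi_X$. For every placement, the law of $\xi$ is equivalent to the product $\mm$ of Wiener and Lebesgue measures. A time is \textsc{inner} if, for both $X$, its $\sim_X$-class lies in the interiors of the intervals of a single block of $\pi_X$.

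Among inner times, $\sim_X$ is given by the following \emph{chart rule}: the two times belong to the same block and have the same height, and no lower height occurs between them in the intervals of that block. Indeed, if $X$ went lower between them, the time at which it starts to do so would be equivalent to the earlier one. It would then lie in the interior of an interval of the block.

\begin{lemma}\label{l.local}
\begin{enumerate}[(i)]
\item The $D$-length of paths in the image of the inner times is a function of $\xi$, and this function does not depend on the placement.
\item Given a limit system, each chart has a probability kernel $\mathsf k(\xi,\cdot)$ with the following property. For finitely many charts with disjoint placements, there are closed sets $\cP_j$ which, given $Z$, are independent with laws $\mathsf k_j(\xi_j,\cdot)$. Once its times are translated to the placement, $\cP_j$ agrees with $\cP$ on quadruples whose trace consists of inner times.
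\end{enumerate}
\end{lemma}
\begin{proof}
(i) Take two samples, with two placements, that have the same data and are conditionally independent given the data. By the chart rule, the correspondence of times is a homeomorphism on the image of the times that are inner for both. It satisfies the hypothesis of Lemma \ref{l.weld} by (Q1).

(ii) Round the intervals to even times, so that their numbers of letters depend only on the chart. The discrete data are the letters in the intervals and the relative heights. Define links by the chart rule, and let $\cP^N_j$ be the resulting set of quadruples. It is a function of the discrete data. The argument before the lemma shows that, near a compact set of inner times, these links eventually coincide with the true ones.

Let $\mm^N_j$ be the law of the letters times the normalised counting measure on the relative heights. Consider the image of $\mm_j^N$ under the map that returns the rescaled data and $\cP^N_j$. Along a subsequence it converges vaguely, for all the countably many charts. The limit has the form $\mm_j(d\xi)\mathsf k_j(\xi,\cdot)$, which defines the kernel.

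Now place several charts disjointly. Given the letters in the intervals, the walks in the gaps between consecutive intervals are independent. The relative heights of all the charts are part of a unimodular affine coordinate system for the displacements of these walks. Let $H_j$ be continuous, and let $\Psi$ be bounded, continuous, and zero when the heights of the intervals are large. The local limit theorem and the invariance principle for bridges give
\[
\E\Big[\Psi(Z^N)\prod_jH_j(\cP_j^N)\Big]=\int\psi\,\prod_jH_j(\cP^N_j)\ d\bigotimes_j\mm_j^N+o(1).
\]
Here $\psi$ is the continuous function $\E[\Psi(Z)\mid\xi_1,\xi_2,\dots]$ multiplied by the density of the data. It remains to let $N\to\infty$.
\end{proof}

\section{Infinite continuous volume}\label{s.ic}

The goal of this section is the following result.

\begin{thm}\label{t.rigid}
Every regular limit system belongs to $\cL(c)\cap\cU(c)$ for some constant $c\in[0,\infty)$.
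\end{thm}

\subsection{A Peierls estimate}
For $v\in\Z$, let $\cC_v=\eta([v,v+1])$. Two integers are \textsc{$X$-adjacent} if their intervals contain $\sim_X$-equivalent times, and \textsc{adjacent} if this holds for $L$ or for $R$, that is, if their cells meet. This graph is the mated-CRT map, a one-ended planar triangulation \cite{GHS}. We write $\cB_r(\cdot)$ for its $r$-neighbourhoods, and $\osc v$ for the sum of the oscillations of $L$ and $R$ on $[v,v+1]$.

If $m_v=\min_{[v,v+1]}X$, then $v$ and $w>v+1$ are $X$-adjacent exactly when $\max(m_v,m_w)\le\min_{[v+1,w]}X$. In particular $X$-adjacency is non-crossing. Recall that there are at most $C^n$ non-crossing graphs on $n$ ordered points.

Let $O_v$ be the interior of the union of the cells of $\cB_1(v)$. The maximal intervals of $\cB_2(v)$, partitioned into components for $L$- and $R$-adjacency, form a chart. All times in $\eta^{-1}(O_v)$ are inner for it. A \textsc{local rule} declares each $v$ good or bad, in the same way for all $v$, as a function of:
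\begin{itemize}
\item this chart, the position of $v$ in it, and its data;
\item the metric $D_{O_v}$ and the quadruples with $\eta(F)\subset O_v$;
\item possibly, the points in $\eta^{-1}(O_v)$ of an independent Poisson process.
\end{itemize}
Applied to $\sS^\eps$, a local rule classifies the \textsc{$\eps$-cells} $\eta([v\eps,(v+1)\eps])$ of $\sS$. We write $\cC_S$ for the union of the cells of a set $S$.

\begin{prop}\label{p.peierls}
There are universal constants $p,c_0>0$ with the following property. Fix $\alpha,T>0$. Consider a limit system and a local rule for which an $\eps$-cell is bad with probability at most $p$. With probability tending to $1$ as $\eps\to0$, uniformly in the system and the rule, the following holds for every finite connected set $S$ of $\eps$-cells such that $\cC_S$ meets $\eta([-T,T])$ and $\diam\cC_S\ge\alpha$.
\begin{enumerate}[(a)]
\item The set $S$ contains at least $c_0|S|$ good cells $v$ with pairwise disjoint $O_v$.
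\item Any two points of $\cC_S$ are within distance $\alpha$ of the two ends of a path of at most $2|S|$ good cells, all within distance $\alpha$ of $\cC_S$.
\end{enumerate}
\end{prop}

We prove it with two lemmas, stated for unit cells.

\begin{lemma}\label{l.conn}
For $S=\{i_1<\dots<i_n\}$, we have $\P(S\text{ is connected})\le C^n\prod_{j<n}(i_{j+1}-i_j)^{-3/2}$.
\end{lemma}
\begin{proof}
Fix $X$. The components of $S$ for $X$-adjacency form a non-crossing partition $\pi$. Call \emph{arc} a pair of consecutive elements of a block. Call \emph{gap} each of the $n-1$ intervals $[i_j+1,i_{j+1}]$, which may have length $0$. Assign each gap to the innermost arc above it, if there is one, and let $g_e$ be the total length of the gaps of the arc $e$. We first show that a given $\pi$ occurs with probability at most
\begin{equation}\label{e.arcs}
C^n\prod_e(1+g_e)^{-3/2}.
\end{equation}

Put $\Theta=\sum_{v\in S}\osc v$, and $h_e=d_X(v+1,w)$ for an arc $e=(v,w)$. In the tree coded by $X$, consider the segments that join $v$ to $v+1$. Those of two $X$-adjacent cells meet, so those of a block form a subtree. Visiting points of this subtree in contour order covers it at most twice. Hence $\sum_eh_e\le4\Theta$ when $\pi$ occurs.

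The interval $[v+1,w]$ under $e$ is made of the gaps of $e$ and the spans of the blocks nested directly under $e$. The displacement of $X$ over such a span is bounded by the sum of $\osc$ and $h$ over the cells and arcs of that block. Let $W_e$ be the concatenation of the increments of $X$ on the gaps of $e$. We obtain integers $H_e\ge1$ with
\[
\sum_eH_e\le9\Theta+n,\qquad \min W_e\ge-H_e,\qquad |W_e(g_e)|\le H_e.
\]
The $W_e$ are independent Brownian motions, and they are independent of $\Theta$. By the reflection principle, the last two conditions have probability at most $CH_e^3(1+g_e)^{-3/2}$. Summing over $(H_e)$ gives the bound
\[
\E[e^{9\Theta+n}]\prod_e\sum_{H\ge1}CH^3e^{-H}(1+g_e)^{-3/2},
\]
which proves \eqref{e.arcs}.

Now fix partitions for $L$ and $R$ that together connect $S$. Form a graph whose vertices are the arcs of both partitions and one more vertex $o$. Each gap is an edge that joins its $L$-arc to its $R$-arc, with $o$ in place of a missing arc.

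This graph has no cycle. Indeed, a cycle is a non-empty set of gaps of which every arc owns an even number. Every arc then lies above an even number of them. So the parity of the number of these gaps to the left of $v$ is constant on blocks, hence on $S$, which is absurd.

Orient this forest away from a root in each component, with $o$ as the root of its own. This assigns to the $j$-th gap an arc with $1+g_e\ge i_{j+1}-i_j$, and distinct gaps get distinct arcs. We conclude by \eqref{e.arcs} and the independence of $L$ and $R$, since there are at most $16^n$ pairs of partitions.
\end{proof}

Since $\frac34\cdot\frac32>1$, the sum of $\P(S\text{ is connected})^{3/4}$ over sets $S\ni0$ of size $n$ is at most $C^n$. Say that a property holds \textsc{typically} if, with probability $1-O(2^{-n})$, it holds for all finite connected $S\ni0$ with $|S|\ge n$. The inequality $\P(E\cap E')\le\P(E)^{3/4}\P(E')^{1/4}$ gives the following principle.

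\begin{quote}
$(*)$ For every $A$ there is $\zeta>0$ such that, if each $S$ is given at most $A^{|S|}$ events of probability at most $\zeta^{|S|}$, then typically none of them occurs.
\end{quote}

\begin{lemma}\label{l.deg}
For every $\theta>0$ there is $K$ such that, typically,
\begin{equation}\label{e.deg}
\sum_{v\in A}(\deg v+\osc v)\le K|A|+\theta|S|\qquad\text{for all }A\subset S.
\end{equation}
Moreover, for every $\theta>0$ there is $K$ such that, typically, all but $\theta|S|$ elements of $S$ are \emph{$K$-tame}: $\cB_5(v)$ has at most $K$ cells, all with $\osc\le K$.
\end{lemma}
\begin{proof}
Let $S'=\cB_1(S)$. For any $\theta'>0$, oscillations have all exponential moments, so $(*)$ gives $K'$ such that typically $\sum_{v\in S'}(\osc v-K')_+\le\theta'|S'|$.

Let $w_1<\dots<w_r$ be the $X$-neighbours of $v$ to its right. Consecutive ones are $X$-adjacent. The minima $m_{w_1}>\dots>m_{w_{r-1}}$ lie in the range of $X$ on $[v,v+1]$. For $1<j<r$, call $w_j$ \emph{flat} if $m_{w_{j-1}}-m_{w_j}\le\delta$. Then $r\le2+\delta^{-1}\osc v+\#\{\text{flat }w_j\}$. A given $w$ is flat for at most one $v$, namely the last cell before $w$ with a lower minimum.

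The pairs $(w_{j-1},w_j)$ form a non-crossing graph on $S'$. Given the past, the minimum of a cell has density at most $1$. So $m$ prescribed pairs with distinct right ends all have close minima with probability at most $(2\delta)^m$. By $(*)$, for small $\delta$ there are typically at most $\theta|S'|/8$ flat cells. Neighbours to the left are treated symmetrically.

Choosing $\theta'$ after $\delta$, we obtain \eqref{e.deg} with $S'$ in place of $S$ on the right. The case $A=S$, $\theta=1/2$ gives $|S'|\le C_1|S|$ for a universal $C_1$, and \eqref{e.deg} follows.

Apply \eqref{e.deg} to $\cB_5(S)$. The set $A$ of its cells with very large $\deg+\osc$ is an arbitrarily small fraction of $S$. Five more applications show that the same is true of $\cB_5(A)$. This is the second claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.peierls}]
We first work with unit cells and show that
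\begin{equation}\label{e.few}
\text{for every }\theta>0\text{ there is }p>0\text{ such that typically at most }\theta|S|\text{ cells of }S\text{ are bad.}
\end{equation}
Choose $K$ so that at most $\theta|S|/2$ cells are not $K$-tame. If more than $\theta|S|$ cells are bad, we can find $m=\lceil\theta|S|/2K\rceil$ tame bad cells $v_j$ at mutual distances at least $6$. The set $S'=S\cup\bigcup_j\cB_2(v_j)$ is connected, and $|S'|\le2|S|$ for large $S$.

Call \emph{shape} of $v$ the chart of $\cB_2(v)$ together with the position of $v$ in it. Tame cells have finitely many shapes. Given $S'$, there are at most $C^{|S'|}$ choices for the $v_j$, their balls and their shapes $\sigma_j$. Fix one choice. All the intervals involved are separated by gaps of length at least $1$. By Lemma \ref{l.local}, given $Z$ and on the event that this choice occurs, the $v_j$ are all bad with probability $\prod_j\rho_{\sigma_j}(\xi_j)$. Here the function $\rho_\sigma$ depends on the shape but not on the placement.

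The event that a given set is $\cB_2(v)$, with shape $\sigma$, is a function of the increments in its intervals and of the displacements and minima of $L$ and $R$ in its gaps. The laws of these variables are equivalent for different placements. So the set of data for which this event has positive conditional probability does not depend on the placement, up to null sets. Let $\mathcal A_\sigma$ be the part of this set on which all oscillations are at most $K$. The relative heights are bounded on $\mathcal A_\sigma$, so $\mm(\mathcal A_\sigma)<\infty$.

Using one fixed placement, we get $p\ge\int\rho_\sigma w_\sigma\,d\mm$, for a function $w_\sigma$ that is positive on $\mathcal A_\sigma$ and depends only on $\sigma$. Hence $\int_{\mathcal A_\sigma}\rho_\sigma\,d\mm\le\zeta'$, where $\zeta'\to0$ as $p\to0$, uniformly in the system and the rule.

Given the increments in the intervals, the relative heights of all the charts are the image of the gap displacements under an affine map with an integer matrix of full rank. The displacements are independent Gaussian variables of variance at least $1$, so the relative heights have joint density at most $1$. The fixed choice thus occurs, with all $v_j$ tame and bad, with probability at most $(\zeta')^m$. Now \eqref{e.few} follows from $(*)$.

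Call a cell \emph{suspect} if it is bad or adjacent to a bad cell. Apply \eqref{e.few} and \eqref{e.deg} to $\cB_1(S)$. For a universal $p$, typically at most $|S|/4$ cells of $S$ are suspect.

We return to $\eps$-cells, take $n=\log^2(1/\eps)$, and use a union bound over the cells in $[-T,T]$. By (Q3), connected sets of fewer than $n$ cells have diameter $o(1)$, so our estimates apply to all the sets $S$ of the statement. For a universal $K$, half of the cells of $S$ are good and $K$-tame. This gives (a).

For (b), let $S''$ be the union of $S$ and the clusters of suspect cells that meet $S$. These clusters have fewer than $n$ cells, and $|S''|\le2|S|$. Fill in the holes of each bad cluster that meets $S$, and keep the maximal filled sets. They have diameter $o(1)$. Their outer boundaries consist of good cells of $S''$, and they are connected because the graph is a one-ended triangulation \cite{Tim}. Take a path in $S$ between the two points. Reroute it along these boundaries, and drop its initial and final parts if they lie in a filled set.
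\end{proof}

\begin{cor}\label{c.count}
There is a universal $C_0$ such that, with probability tending to $1$, all the sets $S$ of Proposition \ref{p.peierls} satisfy $\diam\cC_S\le C_0\eps^{1/d}|S|$. If $S$ is the set of cells met by a path $P$, then also $\eps^{1/d}|S|\le C_0\len(P)$.
\end{cor}
\begin{proof}
Declare $v$ good if $\cC_v$ has $D_{O_v}$-diameter at most $K$ and $D(\cC_v,\partial O_v)\ge1/K$, where $K$ is large. Use (b) with $\alpha/4$ for the first bound, and (a) for the second.
\end{proof}

\subsection{From small scales to large scales}

\begin{lemma}\label{l.lower}
Let $0\le c<c'$. There are $\kappa>0$ and an open neighbourhood $\cV$ of $\cL(c')$ with the following property. If $\sS_n\in\overline\cV\cap\cL(c)$ and $M_n\to\infty$, then every limit point of $\sS_n^{M_n}$ belongs to $\cL(c+\kappa)$.
\end{lemma}
\begin{proof}
Take $c<c''<c'$. Declare $v$ good if $D(\cC_v,\partial O_v)>2\delta$ and if $\lambda>c''\delta$ for every quadruple with $\eta(s)\in\cC_v$, $\eta(F)\subset O_v$ and $D(s,t)=\delta$. Choose $\delta$ so that the first condition fails with probability less than $p/2$. The existence of a quadruple with trace in a given compact set, $D(s,t)=\delta$ and $\lambda\le c''\delta$ is a closed condition, and it has probability zero in $\cL(c')$. So $0$ is bad with probability at most $p$ in a neighbourhood of $\cL(c')$.

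Put $\eps=1/M_n$. Consider a quadruple of $\sS_n^{M_n}$ with $F\subset[-T,T]$ and $D(s,t)\ge\alpha$, and let $S$ be the set of $\eps$-cells that meet $\eta(F)$. By (P2) and Proposition \ref{p.peierls}(a), we can cut out of it $c_0|S|$ disjoint pieces, each with displacement $\delta\eps^{1/d}$ and length at least $c''\delta\eps^{1/d}$. We use $\cL(c)$ on the remaining pieces. By Corollary \ref{c.count},
\[
\lambda\ge cD(s,t)+(c''-c)\delta\eps^{1/d}c_0|S|\ge\big(c+(c''-c)\delta c_0/C_0\big)D(s,t).
\]
This holds for all such quadruples with probability tending to $1$, so it passes to the limit.
\end{proof}

\begin{lemma}\label{l.upper}
A regular system $\sS$ belongs to $\cU(C)$ for some $C$. If $C_*$ is the smallest such constant, then no limit point of $\sS^\eps$ as $\eps\to0$ belongs to $\cU(C')$ with $C'<C_*$.
\end{lemma}
\begin{proof}
Declare $v$ good if $\cC_v$ has $\dd_{O_v}$-diameter at most $K$. By \eqref{e.reg}, for large $K$ an $\eps$-cell is bad with probability at most $p$, for every $\eps\le1$. Let $P$ be a path in an open set $O$. Proposition \ref{p.peierls}(b) and Corollary \ref{c.count} give two points, arbitrarily close to the ends of $P$, at $\dd_O$-distance at most $2KC_0\len(P)$. The first claim follows by continuity.

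Suppose that $\sS^\eps$ converges along a sequence to an element of $\cU(C')$, and take $C'<C''<C_*$. Declare $v$ good if $D(\cC_v,\partial O_v)>2\delta$ and if $\dd_{O_v}(x,y)\le C''\delta$ whenever $x\in\cC_v$ and $D(x,y)=\delta$. For small $\delta$, this fails in the limit with probability less than $p/2$, even with $C'$ in place of $C''$. By \eqref{e.equi} it suffices to check finitely many pairs, and the existence of a quadruple in an open set is an open condition. So along the sequence, an $\eps$-cell is eventually bad with probability at most $p$.

By Proposition \ref{p.peierls}(a) and Corollary \ref{c.count}, a geodesic $P\subset O$ then contains at least $c_0\eps^{-1/d}\len(P)/C_0$ disjoint segments of length $\delta\eps^{1/d}$ on which $C''$ can replace $C_*$. Hence $\sS\in\cU(C_*-(C_*-C'')\delta c_0/C_0)$, a contradiction.
\end{proof}

\subsection{Shortcuts are used by geodesics}

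\begin{prop}\label{p.short}
Suppose that the systems $\sS^M$, $M\ge1$, are regular with the same constant, and that $\sS\in\cU(1)\setminus\cL(1)$. Then there is $\theta>0$ such that every limit point of $\sS^M$ as $M\to\infty$ belongs to $\cU(1-\theta)$.
\end{prop}

\begin{proof}
\emph{Step 1: a shortcut with accessible ends.}
Call a quadruple \emph{exposed} if $\eta(s)$ and $\eta(t)$ lie on the boundary of the convex hull of $\eta(F)$. We claim that, with positive probability, some exposed quadruple has $\lambda<D(s,t)$. The argument resembles the decomposition of a walk into bridges \cite{HW}.

Suppose that there is none, and take any quadruple. Cut it at a point $z_1$ of $\eta(F)$ that is farthest from $\eta(s)$ in Euclidean distance. Consider either piece, say from $x$ to $z_1$. Inductively, cut the piece from $x$ to $z_j$ at a point $z_{j+1}$ that is farthest from $z_j$. The piece between $z_{j+1}$ and $z_j$ is exposed, so $\sum_jD(z_j,z_{j+1})$ is at most the length of the piece from $x$ to $z_1$. Then $|x-z_j|\le|z_{j+1}-z_j|\to0$, and this length is at least $D(x,z_1)$. Hence $\sS\in\cL(1)$, a contradiction.

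\smallskip
\emph{Step 2: seeds.}
From the two ends of an exposed quadruple we draw outward normal rays to the convex hull. They are disjoint. We pick a point $x_i$ on each ray, very near its origin, and cover $\eta^{-1}(\eta(F))$ closely by the interiors of rational intervals.

There are countably many possible choices. So we obtain a fixed chart, numbers $\lambda,\kappa>0$, open intervals $A_1,A_2$ and a finite union $V$ of open intervals with the following property. Let $A_1,A_2,V$ move with the intervals of the chart, and let $U$ be the union of the latter. With positive probability, a non-empty open set of placements satisfies:
\begin{enumerate}[(S1)]
\item $\overline V$ consists of inner times, and each block of $\pi_X$ is connected by $\sim_X$-identifications between its intervals;
\item there are points $x_1,x_2$ with $D(x_1,x_2)>\lambda+11\kappa$ and $\eta(A_i)\subset B(x_i,\kappa)$, and two disjoint arcs from $x_1$ and $x_2$ to infinity, the $i$-th of which avoids $\eta(U)\cup\overline B(x_{3-i},2\kappa)$;
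\item some quadruple goes from $A_1$ to $A_2$, with trace in $V$ and length less than $\lambda$.
\end{enumerate}
Let $\rho(\xi)$ be the probability of (S3) under $\mathsf k(\xi,\cdot)$. By Lemma \ref{l.local} and Fubini's theorem, almost surely,
\begin{equation}\label{e.rho}
\P(\text{(S3)}\mid Z)=\rho(\xi)\qquad\text{for almost every placement satisfying (S1).}
\end{equation}
A \emph{seed} is a placement that satisfies (S1), (S2) and $\rho(\xi)>0$. This notion depends only on $Z$. With positive probability, the seeds have positive Lebesgue measure.

Consider a cell $\cC=\eta([0,T])$, where $T$ is an independent exponential time, and fix $a>0$. Call $\cC$ \emph{rich} if each point at distance at least $5a$ from $\partial\cC$ in $\cC$ is the centre of a Euclidean disk $W$ with $\diam W<a/100$ whose interior contains $\eta(U)\cup\overline B(x_1,2\kappa)\cup\overline B(x_2,2\kappa)$, for a set of seeds of positive measure. Replace $\sS$ by $\sS^{M_0}$, and rescale the chart, $\lambda$ and $\kappa$ accordingly. By the ergodic theorem and the continuity of $\eta$, the cell is rich with probability tending to $1$ as $M_0\to\infty$.

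\smallskip
\emph{Step 3: attracting a geodesic to a seed.}
A \emph{deep pair} is a pair of points of $\cC$ with $D(u_1,u_2)=2a$ and $D(u_1,\partial\cC)\ge10a$. Fix a countable family of smooth compactly supported $[0,1]$-valued functions that contains, for each compact subset of an open set, a function equal to $1$ on the former and supported in the latter. Let $\Phi$ be the set of rational linear combinations of two of them.

Let $\cC$ be rich, and let $(u_1,u_2)$ be a deep pair. Take a geodesic between them, with midpoint $z$, and a seed in the disk $W$ centred at $z$. We construct $\phi\in\Phi$, supported in $B(u_1,4a)$ and vanishing near $\eta(U)$, and compact sets $Q_1,Q_2$ such that, with $D'=D_{h+\phi}$:
\begin{enumerate}[(T1)]
\item $u_i$ is interior to $Q_i$, $\diam Q_i<1.1a$, $\phi\ge0$ outside $Q_1\cup Q_2$, and the closure of $\{\phi>0\}$ lies in $B(u_1,2a)\cap B(u_2,2a)$;
\item for all $z_i\in Q_i$, we have $\lambda+6\kappa\le D'(z_1,z_2)<a/2$ and $D'(z_i,\eta(A_i))\le2\kappa$.
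\end{enumerate}

Follow the geodesic from each $u_i$ until it hits $W$. Follow the arc of (S2) from each $x_i$ until it leaves a slightly smaller disk. Join these pieces by two disjoint arcs in the annulus between the disks. After a small perturbation we get disjoint paths $\tau_i$ of finite length from $u_i$ to $x_i$, such that $\tau_i$ avoids $\eta(U)\cup\overline B(x_{3-i},2\kappa)$.

Take $\kappa'<\kappa/3$ so small that the closed $3\kappa'$-neighbourhoods of the $\tau_i$ keep these properties, and let $Q_i$ be the closed $\kappa'$-neighbourhood of $\tau_i$. Define the wall
\[
\Sigma=\overline B(z,a/4)\cap\bigcup_{i=1,2}\Big(\{2\kappa'\le D(\cdot,\tau_i)\le3\kappa'\}\setminus B(x_i,2\kappa)\Big).
\]
Let $\psi_+$ be equal to $1$ on $\Sigma$, supported in $B(z,a/3)$, and zero near $\eta(U)$, near the $Q_i$ and near the $\overline B(x_i,\kappa)$.

A path from $Q_1$ to $Q_2$ of length at most $D(x_1,x_2)<a/100$ stays in $B(z,a/4)$, because $Q_1$ and $Q_2$ are close to the two halves of a geodesic. Such a path either meets both balls $B(x_i,2\kappa)$ or spends length at least $\kappa'$ in $\Sigma$. So $D_{h+c\psi_+}(Q_1,Q_2)$ is at least $D(x_1,x_2)-4\kappa$ for large $c$. It is continuous in $c$, and at most $D(x_1,x_2)$ at $c=0$. Choose a rational $c\ge0$ for which it is within $5\kappa$ of $D(x_1,x_2)$.

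Let $\psi_-$ be equal to $1$ on $\tau_1\cup\tau_2$ and supported in the interior of $Q_1\cup Q_2$. Put $\phi=c\psi_+-c'\psi_-$, with $c'$ so large that the $\tau_i$ have $D'$-length less than $\kappa'$. The term $c'\psi_-$ does not change the distance between $Q_1$ and $Q_2$, and every point of $Q_i$ is within $D'$-distance $\kappa$ of $x_i$. This gives (T1) and (T2).

\smallskip
\emph{Step 4: a modification with bounded density.}
Let $\nu$ be the law of the triple $\omega$ formed by $T$, $Z|_{[0,T]}$ and the quadruples with trace in $(0,T)$. On the interior $O$ of $\cC$, define the weight
\[
w=\dd_O+(\kappa/a)D_O .
\]

Take the circle-average embedding of the cone, and add a constant so large that $\cC$ lies in the unit disk with probability close to $1$. We modify $\omega$ as follows. Sample $(h,\eta)$ from its conditional law given $(T,Z|_{[0,T]})$, and sample $\phi$ from a fixed law that charges every element of $\Phi$. Abort unless $\cC$ is in the unit disk and $\phi$ is supported in $O$. Let $T'$ and $Z'$ be the area and the boundary length process of $\cC$ for $h+\phi$. Finally, sample the quadruples from their conditional law under $\nu$ given $(T',Z')$. This defines $\omega'$, and we use primes for its distances and weights.

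Inside the unit disk, $h$ is a Gaussian free field plus a logarithm. The time change from $h$ to $h+\phi$ is bi-Lipschitz. By the Cameron--Martin theorem, the law of $\omega'$ is therefore absolutely continuous with respect to $\nu$.

Say that the modification \emph{succeeds} for a deep pair if $\phi$ is supported in $B(u_1,4a)$ and there are $Q_1,Q_2$ that satisfy (T1) and
\begin{equation}\label{e.succ}
w'(z_1,z_2)+\kappa<D'(z_1,z_2)<a/2\qquad\text{for all }z_i\in Q_i .
\end{equation}
We claim that, for a rich cell in the unit disk, success has positive probability given $(h,\eta,T)$.

Since $\Phi$ is countable, one function $\phi$ works in Step 3 for a set of seeds of positive measure. It vanishes near $\eta(U)$, so the time change translates each interval of such a seed and preserves the increments on it. The relations $\sim_X$ depend only on the unparametrised curve. Hence (S1) is preserved, and so are the relative heights, because the blocks are connected. The translated placement thus has the same data. The time change preserves null sets, so \eqref{e.rho}, (P1) and absolute continuity show that (S3) holds in $\omega'$ with positive probability. On this event, (T2) and $\cU(1)$ give $\dd'_O(z_1,z_2)\le\lambda+4\kappa$, and \eqref{e.succ} follows.

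Success is an open condition on the pair, and deep pairs form a compact set. So the probability of success is bounded below over deep pairs. Now also abort if the density of the law of $\omega'$ with respect to $\nu$ exceeds $\Lambda$ at $\omega'$. We obtain a sub-Markov kernel $\Pi$ with
\begin{equation}\label{e.kernel}
\nu\Pi\le\Lambda\nu .
\end{equation}
Call $\omega$ \emph{black} if, for each deep pair, $\Pi(\omega,\cdot)$ succeeds with probability at least $1/\Lambda$. This depends only on $(T,Z|_{[0,T]})$. By taking $M_0$, the added constant and then $\Lambda$ large, we make $\nu(\text{black})$ as close to $1$ as we wish.

\smallskip
\emph{Step 5: counting.}
Cut time at the points $T_i$ of an independent Poisson process, with a point $T_0=0$ added. By (P1), the resulting \emph{Poisson cells} $\omega_i$ are independent with law $\nu$. Declare a unit cell $v$ good if:
\begin{itemize}
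\item $D(\cC_v,\partial O_v)>3\delta$;
\item every Poisson cell within distance $\delta$ of $\cC_v$ is black and has diameter less than $\delta$;
\item every geodesic of length $\delta$ started in $\cC_v$ contains a deep pair of one of these cells.
\end{itemize}
This is a local rule, apart from the boundedly many separated cells affected by $T_0$, which we discard. Choose $\delta$ small, then the Poisson rate large, then $a$ small, and finally the parameters of Steps 2 and 4. The choice of $a$ is possible by (Q4) and the compactness of the set of geodesics involved. Then $v$ is bad with probability at most $p$.

Let $D^-(x,y)$ be the infimum of the total weight of chains from $x$ to $y$. A step of a chain has weight $D$, or weight $w$ if both its ends are in the interior of the same Poisson cell. Fix $t,\beta>0$, let $M\to\infty$, and put $b=\beta M^{1/d}$. Take $x=\eta(T_0)$ and $y=\eta(T_m)$, where $m$ is deterministic and $T_m/M\to t$. Let $P$ be a measurably chosen geodesic from $x$ to $y$, and put
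\[
\Delta=D(x,y)-D^-(x,y),\qquad E_j=\{\Delta\le j\delta,\ D(x,y)\ge b-j\delta\}.
\]

Call a Poisson cell \emph{usable} if it is black, has diameter less than $\delta$, and has a deep pair on $P$. By Proposition \ref{p.peierls}(a) and Corollary \ref{c.count}, outside an event of probability $o(1)$ there are at least $c_1b$ usable cells whenever $D(x,y)\ge b/2$. Here $c_1>0$ is universal. Call a Poisson cell a \emph{trap} if its interior contains a segment of $P$ whose ends have weight $w$ smaller than the length of the segment minus $\kappa$. There are at most $\Delta/\kappa$ traps.

Apply a successful modification to a usable cell. Its boundary lengths do not change. By Lemma \ref{l.weld}, the metric of the new configuration is therefore $D'$, the metric $D$ modified by $\phi$ in that cell. By (T1), the parts of $P$ outside the segment $[u_1,u_2]$ avoid $\{\phi>0\}$. Hence
\[
D'(x,y)\le D(x,y)-2a+a/2 .
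\]
A path that misses $Q_1$ or $Q_2$ has $D'$-length at least $D(x,y)-1.1a$. So every new geodesic meets both sets. By \eqref{e.succ}, its segment between them is too short to reach the boundary of the cell, and the cell has become a trap.

In any path or chain, the part between the first and the last visit to the cell can be replaced by a $D$-geodesic of length less than $\delta$. Thus $D(x,y)$ and $D^-(x,y)$ decrease by at most $\delta$, and the modification maps $E_j$ into $E_{j+1}$. Summing over the modified cell and using \eqref{e.kernel}, we get for $j\delta\le b/2$
\[
\frac{c_1b}\Lambda\big(\P(E_j)-o(1)\big)\le\Lambda\sum_i\P(E_{j+1},\ i\text{ is a trap})\le\frac{\Lambda(j+1)\delta}\kappa\,\P(E_{j+1}).
\]
So there is $\theta>0$, independent of $t$ and $\beta$, such that $\P(E_j)\le o(1)+\frac12\P(E_{j+1})$ uniformly in $j\le4\theta b/\delta$. By iteration, $\P(D(x,y)\ge b,\ \Delta\le\theta b)\to0$.

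Since $\sS\in\cU(1)$, a chain of total weight $\lambda$ yields a quadruple of length at most $\lambda+1$. Each weight is at least $(\kappa/a)D$, so the trace of this quadruple stays within distance $(a/\kappa)\lambda+o(M^{1/d})$ of $x$. As $t$ and $\beta$ are arbitrary, stationarity shows that every limit point of $\sS^M$ satisfies \eqref{e.conf} with $C=1-\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.rigid}]
Let $C_*$ be as in Lemma \ref{l.upper}. We may assume that $C_*>0$. The set of limit points of $\sS^\eps$ as $\eps\to0$ is non-empty, compact and invariant under all dyadic scalings. Its elements are regular with the same constant and belong to $\cU(C_*)$. If one of them were outside $\cL(C_*)$, Proposition \ref{p.short} would give another one in $\cU((1-\theta)C_*)$, contradicting Lemma \ref{l.upper}. So they all belong to $\cL(C_*)$.

Let $c_*$ be the largest $c$ such that $\sS\in\cL(c)$. If $c_*<C_*$, apply Lemma \ref{l.lower} with $c=c_*$, $c'=C_*$ and $\sS_n=\sS^{1/M_n}$. It gives $\sS\in\cL(c_*+\kappa)$, a contradiction.
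\end{proof}

\section{Infinite discrete volume}\label{s.id}

From now on $k\le f$ and $\ell=(2f+k)/3k$, so that $q=(f-k)/(2f+k)$. With this choice, $3k$ blossoms contain $f-k$ quadrangles on average. All limits are taken as $f\to\infty$.

\begin{prop}\label{p.inf}
There is a constant $C$ with the following property. Suppose that $\sqrt f\log^Cf\le k\le f$, and let $N=2^{\lfloor\log_2k\rfloor}$. Every sequence has a subsequence along which, for suitable normalisations $a$, \eqref{e.reg} holds and $\sS(\ell,N,a)$ converges to an element of $\cL(1)\cap\cU(1)$.
\end{prop}

Theorem \ref{t.rigid} allows the limit to be zero. To exclude this we need a lower bound at one scale.

\subsection{The lower bound at the Brownian scale}

\begin{lemma}\label{l.base}
Along a subsequence, there are powers of two $N_0$, with $N_0/\ell\to\infty$ and $N_0/\ell\le\log\log f$, such that all limit points of $\sS(\ell,N_0,\sqrt\ell/\log^3f)$ belong to $\cL(1)$.
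\end{lemma}
\begin{proof}
We claim that for fixed $A$, with high probability,
\begin{equation}\label{e.base}
\begin{array}{c}
\text{no path of length at most }\sqrt\ell/\log^{5/2}f\text{ with trace in }[-A\ell,A\ell]\\
\text{joins two hole vertices at tree distance at least }\sqrt\ell .
\end{array}
\end{equation}
If $\ell$ is bounded, such a path has length zero. Label links never identify two hole vertices (see the appendix), so \eqref{e.base} holds. We may thus assume that $\ell\to\infty$.

The likelihood ratio of one blossom with parameter $\ell$, with respect to parameter $\infty$, is at most $2(1-q)=1+1/\ell$. The window contains $O(\ell)$ blossoms with high probability. So it suffices to prove \eqref{e.base} for the necklace with parameter $\infty$.

That necklace is the infinite tree-decorated quadrangulation of \cite[Proposition 4.1]{FS23}. Indeed, let the number of faces and then the size of the tree tend to infinity in Proposition \ref{p.bij}. By \eqref{e.pm}, finitely many letters around the root become independent, with $q=1/2$. Each ball is determined by finitely many letters, because the labels and $\sL$ are unbounded below in both directions.

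Let $\mathfrak t(r)$ be the part of the infinite tree formed by the spine up to distance $r$ and the finite trees attached to it. We use the peeling estimate of \cite[Lemmas 4.3 and 4.7]{FS23}, which rests on \cite{CC}. It states that the tree vertices within graph distance $m$ of $\mathfrak t(r)$ lie in $\mathfrak t(r_m)$, where $r_0=r$ and each increment $r_{j+1}-r_j$ exceeds $x$ with conditional probability at most $C/x$. By truncating the increments at $r$, we get $\P(r_m\ge2r)\le Cm\log r/r$. So with high probability $\mathfrak t(r)$ is at distance at least $r/\log^2r$ from the tree vertices outside $\mathfrak t(2r)$.

Take $r=\sqrt\ell/10$, and apply this estimate from each time of a fixed fine grid in the window. If two vertices are at tree distance at least $10r$, one of them is at distance at least $5r$ from their common ancestor. Seen from a nearby grid time, that vertex is in $\mathfrak t(r)$ and the other is outside $\mathfrak t(2r)$. This proves \eqref{e.base}.

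By a diagonal argument, \eqref{e.base} holds for some $A\to\infty$. Choose $N_0$ with $\ell\ll N_0\ll A\ell$ and $N_0\le\ell\log\log f$. Take a limit quadruple, and cut the approximating paths at their first and last visits to the hole, if there are any. Let $s'$ and $t'$ be the limiting times of these visits. By \eqref{e.base}, $s'\sim_Lt'$.

A piece that avoids the hole has labels in a range of size $o(\sqrt{N_0})$. It can pass over a time $i$ only through a link of label at most $\sR_i$. By Lemma \ref{l.labels}, its ends are $\sim_R$-equivalent in the limit. Hence $s\sim_Rs'\sim_Lt'\sim_Rt$, and every limit quadruple has $D(s,t)=0$.
\end{proof}

\subsection{Propagation through the scales}

\begin{proof}[Proof of Proposition \ref{p.inf}]
Call a law \emph{trivial} if almost surely $(0,1,F,0)\in\cP$ for some $F\subset[0,1]$. Trivial laws form a closed set that is disjoint from $\cL(1)$ and contains $\cU(0)$. Let $\cV$ be the neighbourhood of $\cL(1)$, in the space of all laws of $(Z,\cP)$, given by Lemma \ref{l.lower} for $c=0$ and $c'=1$. We shrink it so that $\overline\cV$ contains no trivial law. Define an upper and a lower scale by
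\[
u_j=\log\big(2^{-j/d}\|Y(2^j)\|_8\big),\qquad v_j=\sup\big\{v:\ \sS(\ell,2^j,2^{j/d}e^v)\in\cV\big\}.
\]
By subadditivity, $u_{j+1}\le u_j+1$. There are constants $K,i_0,J,\beta_0>0$, independent of $\ell$, such that the following hold whenever $2^j/\ell\ge2^J$.
\begin{enumerate}[(1)]
\item We have $v_j\le u_j+K$.
\item For every $\beta>0$, if $2^j/\ell$ is large enough depending on $\beta$, then $v_{j+i}\ge v_j-\beta i-K$ for all $i\ge i_0$.
\item If $u_{j-i}\le u_j+\beta_0i$ for $0\le i\le J$, then $v_j\ge u_j-K$.
\end{enumerate}

If (1) failed, a sequence in $\cV$ with normalisations much larger than $\|Y(2^j)\|_8$ would converge to a trivial law.

For (2), Lemma \ref{l.lower} gives $i_0$ with the following property. For every limit system $\sS\in\overline\cV$ and every $i\ge i_0$, the system $\sS^{2^i}$ with lengths divided by $\kappa$ lies in $\cV$. By compactness, for each fixed $i_1$ the same holds for discrete laws in $\cV$ when $i_0\le i\le2i_1$ and $2^j/\ell$ is large. Thus $v_{j+i}\ge v_j-K$ for these $i$. We iterate this with $i_1\ge K/\beta$.

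If (3) failed for all choices of the constants, we would find a sequence with $v_j-u_j\to-\infty$ along which \eqref{e.reg} holds for $N=2^j$, $a=\|Y(N)\|_8$ and $B=1$. By Theorem \ref{t.rigid}, a subsequential limit lies in $\cL(c)\cap\cU(c)$. If $c>0$, then $v_j\ge u_j+\log c$ eventually, which is absurd.

Suppose that $c=0$. Then any two times in an open interval are joined inside it at zero cost. Together with \eqref{e.equi}, this shows that $Y(2^{-i}N)/a\to0$ in probability for each $i$, and hence in $L^1$. Subadditivity and Rosenthal's inequality give
\[
1=\frac{\|Y(N)\|_8}a\le\frac Ca\Big(2^i\,\E Y(2^{-i}N)+2^{i/8}\|Y(2^{-i}N)\|_8\Big)\le o(1)+C2^{i(1/8-1/d)}.
\]
This is absurd for large $i$, and (3) is proved.

We use (1)--(3) in the following form. Let $j'<j''$ and $\beta\le\beta_0$ depend on $f$. Suppose that (2) holds with $\beta/2$ from $j'$ on, and that
\begin{equation}\label{e.room}
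\beta(j''-j')/2-(u_{j'}-v_{j'})\to\infty .
\end{equation}
By (1) and (2), $(u_{j''}+\beta j'')-(u_{j'}+\beta j')\to\infty$. So a maximiser $j$ of $u_j+\beta j$ on $[j',j'']$ satisfies $j-j'\to\infty$. Then (3) gives $v_j\ge u_j-K$.

Let $2^{j_0}=N_0$. By Lemmas \ref{l.labels} and \ref{l.base}, $u_{j_0}-v_{j_0}\le4\log\log f$. We first take $\beta=\beta_0$, $j'=j_0$ and $j''=j_0+\lceil10\beta_0^{-1}\log\log f\rceil$. This gives $j_1\le j''$ with $v_{j_1}\ge u_{j_1}-K$.

Let $2^{j^*}=N$. Since $k/\ell\ge k^2/f$, we have $j^*-j_1\to\infty$ if the constant $C$ is large enough. We now take $j'=j_1$, $j''=j^*$, and $\beta\to0$ so slowly that (2) and \eqref{e.room} hold. This gives a maximiser $j_2$ with $v_{j_2}\ge u_{j_2}-K$. Put
\[
\bar u=u_{j_2}-\beta(j^*-j_2),\qquad a=N^{1/d}e^{\bar u}.
\]
Then $u_{j^*-i}\le\bar u+\beta i$ for $i\le j^*-j_1$, so \eqref{e.reg} holds. By Theorem \ref{t.rigid}, a subsequential limit belongs to $\cL(c)\cap\cU(c)$.

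By (2), $v_{j^*+i_0}\ge\bar u-O(1)$. So $\sS(\ell,2^{i_0}N,a')\in\cV$ for some $a'$ with $a'/a$ bounded below. If $c$ were $0$, these laws would have a trivial limit point. Hence $c>0$, and we replace $a$ by $ca$.
\end{proof}

\section{Finite volume}\label{s.fin}

Let $k\le f$, and mark a uniform inner vertex of $\q^b$. By Proposition \ref{p.bij} we obtain a uniform necklace, independent of the tree. Thus $\sR$ is a bridge of length $2k$, and the $3k$ blossoms are independent blossoms conditioned to contain $f-k$ quadrangles. We read the letters in two ways.
\begin{itemize}
\item In the \emph{bridge encoding} we start at the root, and $\sL$ records the increments of the tree distance to a uniform vertex of $\tr$. Then $\sL$ is a uniform bridge, and the law of the letters is invariant under cyclic shifts.
\item In the \emph{excursion encoding} we start at the first minimum of $\sR$, and $\sL$ is the contour function of the tree from that corner. By rerooting invariance, $\sL$ is a uniform Dyck path independent of the necklace. By Vervaat's theorem, $Z^{2k}$ converges to two independent Brownian excursions.
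\end{itemize}

\subsection{Comparison with the infinite necklace}

\begin{lemma}\label{l.contig}
Suppose that $k^2/f\to\infty$, and fix $\delta>0$. In both encodings, the law of the letters with times in $[2\delta k,2(1-\delta)k]$ has bounded density with respect to the infinite necklace, on an event of probability tending to $1$.
\end{lemma}
\begin{proof}
For bridges, the walks have bounded density by the local limit theorem. In the excursion encoding, the law of $\sR$ has density at most
\[
2k\,\mathbf 1\{\sR\ge0,\ \sR_{2k}=0\}/\P(\sR_{2k}=0)
\]
with respect to the free walk. Condition on the steps in the window. The initial part stays non-negative with probability $O(k^{-1/2})$. The final part stays non-negative and has the required displacement with probability $O(k^{-1})$. So the density on the window is bounded. The same argument applies to $\sL$.

With high probability, the number $m$ of blossoms outside the window is at least $\delta k$. Put $n=f-k$. It remains to show that $p_m(j)\le C_\delta\,p_{3k}(n)$ for all $j$. By \eqref{e.pm} and our choice of $q$, we have $p_{3k}(n)\ge c(k/f)(1+n)^{-1/2}$.

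Let $J=2j+m$. If $J\ge\delta f/10$, then $p_m(j)\le C(m/J)(1+Jq)^{-1/2}\le C_\delta(k/f)(1+n)^{-1/2}$. Otherwise $k\le f/10$, so $q\ge1/3$, and $Jq-j=(m-J/\ell)/2\ge m/4$. Since $m^2/f\to\infty$, we then have
\[
p_m(j)\le CmJ^{-3/2}e^{-cm^2/J}\le Cmf^{-3/2}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{t.main}}
Suppose first that $k\le f$. Take a subsequence and normalisations $a$ as in Proposition \ref{p.inf}, such that $2k/N$ converges. From now on we divide times by $2k$. After multiplying $a$ by a constant, the infinite necklace still converges to an element of $\cL(1)\cap\cU(1)$.

\emph{Modulus of continuity and area.} Cover the cycle of letters by four overlapping half-cycles, and apply Lemma \ref{l.contig} in the bridge encoding. By \eqref{e.equi}, the following holds in probability as $f\to\infty$ and then $\eps\to0$:
\begin{equation}\label{e.mod}
a^{-1}\max\big\{d_\q(x,y):x,y\text{ have times at cyclic distance at most }\eps\big\}\to0 .
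\end{equation}
In the same way, the conclusion of Lemma \ref{l.labels} on the labels holds on the whole cycle.

The number of quadrangles in a letter has mean $f/2k$ and variance $O(\ell^3)$, and $k\ell^3=o(f^2)$. So, uniformly over cyclic intervals, a fraction $t$ of the letters contains $(t+o(1))f$ faces. These three statements do not depend on the encoding.

\emph{Distances.} We use the excursion encoding and pass to a subsequential limit $(Z,\cP)$. Then $Z$ encodes an LQG sphere, with curve $\eta$ and root $o=\eta(0)=\eta(1)$. Let $I=[\delta,1-\delta]$, and let $O$ be the interior of $\eta(I)$. The excursions are positive on $I$. So with high probability the links between times of $I$ are those of the infinite necklace with the same letters.

In the limit of the infinite necklace, almost surely,
\begin{equation}\label{e.window}
\dd_O\le D_O,\qquad\text{and}\qquad\lambda\ge D_O(\eta(s),\eta(t))\ \text{ whenever }\eta(F)\subset O .
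\end{equation}
The second inequality follows from $\cL(1)$ by cutting the quadruple into pieces of small displacement. The event \eqref{e.window} depends only on the increments of $Z$ on $I$ and on the quadruples with trace inside $I$. By Lemma \ref{l.contig} and (Q5), it also holds almost surely on the sphere. As $\delta\to0$, the sets $O$ exhaust the complement of $o$.

Take a $D$-geodesic between two points, and remove its part between the first and the last visit to a small neighbourhood of $o$. We apply the first inequality of \eqref{e.window} to the two remaining parts, and \eqref{e.mod} near $o$. This shows that the rescaled graph distance is asymptotically at most $D$.

Conversely, cut a discrete geodesic in the same way. The second inequality of \eqref{e.window} applies to the two outer parts, and the neighbourhood of $o$ has small diameter. So the rescaled graph distance is asymptotically at least $D$. By \eqref{e.mod}, we obtain
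\[
\big(a^{-1}d_\q(b_{\lfloor2ks\rfloor},b_{\lfloor2kt\rfloor})\big)_{s,t\in[0,1]}\longrightarrow\big(D(s,t)\big)_{s,t\in[0,1]}
\]
in law, for the uniform topology.

Match each vertex of time $t$ with $\eta(t)$. This correspondence has vanishing distortion and matches the two curves. It also couples the two measures, because $\mu_\q$ is the law of a uniform corner of a uniform face. The original root is at a uniform time. This proves the convergence along the subsequence.

\emph{The spanning case.} Take a quadrangulation with $f$ faces and a spanning tree. Open an edge into a face of degree two, and insert a pendant vertex in that face. The number of ways to do so depends only on $f$, and distances between old vertices do not change. We obtain the model with $f+1$ faces and $f+1$ tree edges, conditioned on the vertex outside the tree having degree one.

In that model all blossoms are trivial, and this degree is the number of times at which $\sR$ attains its minimum. By the cycle lemma, the minimum is unique with probability bounded below. Given this event, $\sR$ read from its minimum is a positive excursion of the walk, which still converges to a Brownian excursion. The conditioning affects neither $\sL$ nor the statements that hold with high probability. So the proof above applies.

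\emph{Normalisation.} Define $a_{f,k}$ by
\[
\E\exp(-\diam(\q)/a_{f,k})=\E\exp(-\diam(\mathbb S)).
\]
The left side is strictly increasing in $a_{f,k}$, so $a_{f,k}/a\to1$ along each of our subsequences. Every sequence has such a subsequence, and the theorem follows.\qed

\appendix
\section{Proof of the bijection}

\begin{proof}[Proof of Proposition \ref{p.bij}]
Call \emph{class} a set of corners that the gluing identifies. The class of minimal label contains no corner followed by a $-$ side, and every other class contains exactly one. Every corner at a hole vertex is followed by a $-$ side, and only hole vertices have several corners. Hence no two hole vertices are identified, and the marked vertex is not on the hole. We do obtain a quadrangulation with a simple boundary and a marked inner vertex.

The generating function of blossoms satisfies $B=1+3gB^2$, so the number of necklaces is
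\[
\binom{3k-1}k[g^{f-k}]B^{3k}=\binom{3k-1}k\,3^{f-k}\,\frac{3k}{2f+k}\binom{2f+k}{f-k}.
\]
This is $f-k+1$ times \eqref{e.count}. It remains to prove injectivity.

Shift the labels so that their minimum is $0$, and give each half-edge the label of the class at its origin. The two halves $e,\bar e$ of an edge have labels that differ by $1$. Around an inner vertex all labels are equal, and unless the vertex is the marked one, some edge leads to a smaller label. Around $b_i$, order the half-edges from the side $b_{i-1}b_i$ to the side $b_ib_{i+1}$. Their labels are non-decreasing, and they jump exactly at the distinguished corners of the petals. The last half-edge with each label leads to a smaller label.

Say that $e'$ \emph{follows} $e$ if they have the same origin and, when this origin is a hole vertex, $e'$ does not come before $e$. Away from the marked vertex we then have
\[
\mathrm{label}(e)=1+\min\{\mathrm{label}(\bar e'):e'\text{ follows }e\}.
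\]
These equations determine the labels, by induction on their value. So the pointed map determines the labels, and hence the central quadrangles of the petals.

We now explore the necklace, starting from the hole and these quadrangles. Along the contour of the explored part, a side where the label decreases is a $-$ side, and a side where it increases is the base of a blossom. Take an increasing side that is immediately followed by a decreasing one. If its blossom is trivial, the two sides are the same edge of the map. Otherwise they are different edges, since the base of a non-trivial blossom is not a glued side. The map therefore tells us which case occurs. In the first case we erase both sides from the contour. In the second we add the quadrangle behind the base. Repeating this reconstructs the necklace.
\end{proof}

\end{document}
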